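\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\calL}{\mathcal L}
\newcommand{\calD}{\mathcal D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ang}{\mathrm{ang}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\title{A Weyl law for the quasinormal modes of the Kerr black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

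\begin{document}

\begin{abstract}
We prove that a rotating subextremal Kerr black hole of mass $M$ has $(C+o(1))(MR)^3$ quasinormal modes with frequency of modulus at most $R$, where $0<C<\infty$. This is the Kerr case of the leading-order Weyl law proposed by Jaramillo et al. The result has three features: (1) the count runs over the whole physical sheet, up to the branch cut, (2) the rotation need not be slow, and (3) the Teukolsky equation of every integer spin is covered, and $C$ does not depend on the spin. The flat end of the spacetime is a transition point in the regime where the frequency is much smaller than the angular momentum. We show that this regime contains no modes. The remaining modes are the intersection points of a radial and an angular spectral curve, which we count using complex WKB and pluripotential theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

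This paper is about the number of ways in which a rotating black hole can ring. Fix a mass $M$, a rotation parameter $0<a<M$, and a spin $s\in\bbZ$. Let $d=\sqrt{M^2-a^2}$, $r_\pm=M\pm d$, and
\[
\Delta=(r-r_+)(r-r_-),\qquad q=1-x^2,\qquad K=\omega(r^2+a^2)-am .
\]
Separating variables in the Teukolsky equation \cite{Teu}, with frequency $\omega$, azimuthal number $m\in\bbZ$ and separation constant $\Lambda$, gives
\begin{align}
\Delta(\Delta f')'&=P_\rad f, & P_\rad&=\Delta(\Lambda-4is\omega r)-(K-is(r-M))^2,\label{eq:rad}\\
q(qg')'&=P_\ang g, & P_\ang&=(a\omega q-m-sx)^2+q(4sa\omega x-\Lambda).\label{eq:ang}
\end{align}
Here $f$ is $\Delta^{s/2}$ times the customary radial function, and $\Lambda-s$ is the customary separation constant. The scalar wave equation is $s=0$, and linearized gravity is $s=\pm2$.

Let $\calZ=\{\omega\ne0:|\arg\omega|<3\pi/4\}$ and $\sigma=s/2+iK(r_+)/2d$. For $\omega\in\calZ$, define solutions of \eqref{eq:rad} by
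\begin{align*}
f_-&=(r-r_+)^{-\sigma}\sum_{n\ge0}c_n(r-r_+)^n,\qquad c_0=1/\Gamma(1-2\sigma),\\
f_+&\sim e^{i\omega r}r^{2iM\omega-s-1}\quad\text{as }r\to\infty\text{ along }\arg r=\vartheta:=\pi/2-\arg\omega .
\end{align*}
We continue $f_+$ to $(r_+,\infty)$ along a large circular arc. Let $g_\pm=(1-x)^{|m+s|/2}(1+x)^{|m-s|/2}F_\pm$ solve \eqref{eq:ang}, with $F_\pm$ holomorphic at $\pm1$ and $F_\pm(\pm1)=1$. For each $m$, the Wronskians
\[
W=\Delta(f_-f_+'-f_-'f_+),\qquad D=q(g_+g_-'-g_+'g_-)
\]
are holomorphic in $(\omega,\Lambda)\in\calZ\times\bbC$.

A \emph{quasinormal mode} is a triple $(\omega,m,\Lambda)$ with $\Re\omega>0$ and $W=D=0$, or the mirror image $(-\bar\omega,-m,\bar\Lambda)$ of such a triple. Its multiplicity is the local intersection number of the curves $\{W=0\}$ and $\{D=0\}$. Let $N(R)$ be the number of quasinormal modes with $|\omega|\le R$, counted with multiplicity.

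\begin{theorem}\label{thm1}
The number $N(R)$ is finite for every $R$. There is a constant $C=C(a/M)\in(0,\infty)$, independent of $s$, such that
\[
N(R)=(C+o(1))(MR)^3\qquad\text{as }R\to\infty .
\]
\end{theorem}

Theorem \ref{thm2}, in \S\ref{sec:thm}, gives a formula for $C$ and the limiting joint distribution of $\omega$ and $m$. To the best of our knowledge, neither a cubic upper bound nor a cubic lower bound was known for Kerr, in any sector. The counting results discussed in \S\ref{subsec:bib} are extended in three directions:
\begin{enumerate}
\item The black hole rotates, so $\Lambda$ is an eigenvalue of a non-self-adjoint operator depending on $\omega$.
\item Modes with arbitrarily strong damping are counted, however close they are to the branch cut along the negative imaginary axis.
\item Electromagnetic and gravitational perturbations are included.
\end{enumerate}

\begin{remark}[The horizon condition]\label{rem:horizon}
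We have $W=0$ if and only if $(r-r_+)^\sigma f_+$ is holomorphic at $r_+$, which is the usual ingoing condition \cite{Lea}. This is Frobenius theory. Note that $f_-$ vanishes identically exactly when $2\sigma$ is a positive integer and no solution contains a logarithm, and then every solution satisfies the condition.
\end{remark}

\subsection{The compactification}\label{subsec:comp}

For $N(R)$ to be finite and of order $R^3$, modes with very large angular momentum must be kept away from low frequencies. The relevant small quantity is $z=\omega/|\Lambda|^{1/2}$. For large $r$, the potential in \eqref{eq:rad} is approximately $|\Lambda|(r^{-2}-z^2)$. Thus two turning points escape to infinity as $z\to0$, and the corner $\{1/|r|=0,\ |z|=0\}$ is a transition point.

We treat it by estimates along complex paths, described in the language of Sussman \cite{Sus}. There, instead of looking for one approximation which is uniform up to the corner, one blows the corner up, works with a different model on each of the two resulting edges, and connects them where the edges meet. Here the blowup resolves $\varrho=|z||r|$. The two edges are:
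\begin{itemize}
\item the \emph{front edge}, parametrized by $\varrho$, where the model is the radial equation on Minkowski space;
\item the \emph{stationary edge}, parametrized by $r$, where the model is \eqref{eq:rad} with $\omega=0$.
\end{itemize}
Along the ray $\arg r=\vartheta$, the differential of the WKB phase is approximately $|\Lambda|^{1/2}\sqrt{1+\varrho^2}\,d\varrho/\varrho$. It does not degenerate where the edges meet. The outgoing condition can therefore be carried from one edge to the other, and on the stationary edge it turns out to be incompatible with the horizon condition. We borrow the two-scale picture and not the theorems of \cite{Sus}, since our paths are complex and we have two small parameters.

\subsection{Bibliographic remarks}\label{subsec:bib}

Jaramillo, Macedo, Meneses-Rojas, Raffaelli and Al Sheikh \cite{JMMRA} proposed a Weyl law for general black holes. Their evidence was a heuristic count and numerics for Schwarzschild, which also suggested that the constant does not depend on the spin of the field.

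In spherical symmetry, S\'a Barreto--Zworski \cite{SZ} described the modes in strips. J\'ez\'equel \cite{Jez} proved an $O(R^3)$ upper bound for Schwarzschild--de Sitter. Hitrik--Zworski \cite{HZ} obtained cubic asymptotics in a narrow sector for Schwarzschild--de Sitter, and a cubic lower bound for Schwarzschild. Stucker \cite{St26} supplied the low-energy estimate missing in the latter case, and so proved a Weyl law for Schwarzschild in a sector below the real axis. His is the closest earlier result, and Proposition \ref{prop:corner} is a Kerr counterpart of his exclusion of low-energy modes.

With rotation, Dyatlov \cite{Dy12,Dy15} described the modes of Kerr--de Sitter in strips, which contain $O(R^2)$ of them. For scalar waves on Kerr, Stucker \cite{St24} defined the modes as poles of a resolvent, and proved a high-energy gap and non-accumulation at $\omega=0$. High overtones with fixed angular quantum numbers are studied in the physics literature \cite{KH,Hat}.

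Several of our tools are classical. Progressive paths are from complex WKB theory \cite{Olv,Fed}. Counting resonances through limits of subharmonic functions is a standard idea; see e.g.\ \cite{DV}. The mass bound in \S\ref{sec:int} is a form of the Oka inequality of Forn{\ae}ss--Sibony \cite{FS}. The period $A_M$ in \S\ref{sec:periods} is the classical limit of the renormalized angular momentum of \cite{MST}.

\subsection{Concluding remarks}

We prove only the leading asymptotics, and we do not evaluate the integral giving $C$ in closed form. Purely imaginary frequencies are not counted. The hypothesis $a\neq0$ is essential to our treatment of the cut, and the extremal case $a=M$ is not covered. Finally, we work throughout with the separated definition of modes, and we do not compare intersection numbers with ranks of residues of a resolvent.

\section{A more precise theorem}\label{sec:thm}

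\subsection{Scaling}

Let $h\to0^+$, let $m=m(h)$ satisfy $hm\to\mu\in\bbR$, and write $\omega=z/h$, $\Lambda=E/h^2$. From now on we multiply $f_-$ by $h^{2\sigma}$, which does not move the zeros of $W$. Set
\[
u_h(z,E)=h\log|W|,\qquad v_h(z,E)=h\log|D| .
\]
These are plurisubharmonic (psh) on $\calZ\times\bbC$. We use $dd^c=\frac i\pi\partial\bar\partial$.

Both equations have the form $Q(Qf')'=Pf$, with $Q=\Delta$ or $Q=q$. With $\kappa=z(r^2+a^2)-a\mu$, the limits of $h^2P$ are the quartics
\[
P^0_\rad=E\Delta-\kappa^2,\qquad P^0_\ang=(azq-\mu)^2-Eq .
\]
They define quadratic differentials $\phi_\rad=P^0_\rad\Delta^{-2}dr^2$ and $\phi_\ang=P^0_\ang q^{-2}dx^2$, which do not involve $s$. Under $r=iax$, the angular differential is the radial one with $M=0$.

Let $\Omega_\pm=a/(r_\pm^2+a^2)$. We single out two exceptional sets in $\calZ\times\bbC$. The first is $\calL=\{\Re z=\mu\Omega_+\}\cup\{\Re z=\mu\Omega_-\}$, where $\Re\kappa(r_+)$ or $\Re\kappa(r_-)$ vanishes. The second is the algebraic curve $\calD$ on which one of the two quartics has a multiple root. Off $\calL$, and for $\mu\ne0$ in the angular case, each differential has two double poles, a fourth-order pole at infinity, and four zeros.

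\subsection{Statement of main theorem}

\begin{theorem}\label{thm2}
For $\mu\ne0$, the functions $u_h,v_h$ converge in $L^1_{\mathrm{loc}}$ to psh functions $u_\mu,v_\mu$. These are given by \eqref{eq:length} and do not depend on $s$. The positive measure
\[
\nu_\mu=dd^c(u_\mu\,dd^cv_\mu)
\]
is well defined and gives no mass to $\{\Re z=0\}$. For every $\psi\in C(\bbC\times\bbR)$,
\begin{equation}\label{eq:main}
\lim_{R\to\infty}\frac1{R^3}\sum_{\substack{\Re\omega>0\\|\omega|\le R}}\psi\Big(\frac\omega R,\frac mR\Big)
=\int_\bbR\int_{\{\Re z>0,\ |z|\le1\}}\psi(z,\mu)\,d\nu_\mu(z,E)\,d\mu ,
\end{equation}
where the sum is over quasinormal modes, with multiplicity. The measure on the right is finite, and it gives positive mass to $\{|\arg z|<\theta\}$ for every $\theta>0$.
\end{theorem}

Theorem \ref{thm1} is the case $\psi=2$. Rescaling $r$ shows that the constant has the form $C(a/M)M^3$.

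\subsection{Sketch of proof}

Some elementary estimates are collected in \S\ref{sec:paths}. The argument then has four steps.
\begin{enumerate}
\item In \S\ref{sec:corner}, we show that every mode has $m^2+|\Lambda|=O(1+|\omega|^2)$.
\item In \S\ref{sec:geo}, we compute $u_\mu$ and $v_\mu$ from geodesics of the flat metrics $|\phi|^{1/2}$. The zeros of $W$ and $D$ accumulate only on real hypersurfaces, called walls, on which a period of $\phi$ is imaginary. The facts needed about periods are proved beforehand, in \S\ref{sec:periods}.
\item Convergence of two divisors does not imply convergence of their intersection, because their sheets could be exponentially close to each other. In \S\ref{sec:int}, we measure this by a positive current, and show that the current vanishes.
\item In \S\ref{sec:limit}, we show that $\nu_\mu$ does not charge the cut and is not zero.
\end{enumerate}
The steps are assembled in \S\ref{sec:main}.

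\section{Progressive paths and a priori bounds}\label{sec:paths}

Let $f$ solve $Q(Qf')'=Pf$ in a variable $y$. Along a path avoiding the zeros of $PQ$, choose a branch of $\sqrt P$ and put
\[
d\zeta=\frac{\sqrt P}{Q}\,dy,\qquad n=\frac{Qf'}{\sqrt P\,f},\qquad \eta=\frac{QP'}{2P^{3/2}} .
\]
Then $d\log f=n\,d\zeta$ and $dn/d\zeta=1-n^2-\eta n$. We call the path \emph{progressive} if $\Re d\zeta\ge c|d\zeta|$ along it, for some $c\in(0,1]$.

\begin{lemma}\label{lem:ric}
Let $0<\delta\le c/2$, and suppose $|\eta|\le c\delta/2$ along a progressive path. If $|n-1|\le\delta$ at one point of the path, then $|n-1|\le\delta$ at all later points.
\end{lemma}
\begin{proof}
Where $|n-1|=\delta$, the derivative of $\frac12|n-1|^2$ with respect to $|d\zeta|$ is at most $-2c\delta^2+\delta^3+2\delta|\eta|<0$.
\end{proof}

Consider a fixed compact path avoiding the zeros and poles of $\phi$, along which $\Re\sqrt\phi>0$. For small $h$ it is progressive and $\eta=O(h)$. So, if $n\to1$ at its initial point, then $n\to1$ along all of it, and the increment of $h\log|f|$ tends to $\Re\int\sqrt\phi$.

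The \emph{end} of $f_-$ or $g_\pm$ will mean the universal cover of a small punctured disc around $r_+$ or $\pm1$. The end of $f_+$ will mean $\{|r|>r_0,\ |\arg r-\vartheta|\le3\pi/4\}$, with $r_0$ large.

\begin{lemma}\label{lem:ends}
Let $f$ be one of $f_\pm,g_\pm$. Assume $\Re z\neq\mu\Omega_+$ if $f=f_-$, and $\mu\ne0$ if $f=g_\pm$. On the end of $f$, we have $h\,d\log f\to\sqrt\phi$ for one branch of the square root, and $h\log|f|$ converges to a pluriharmonic function independent of $s$. The convergence is locally uniform in the point and in $(z,E)$.
\end{lemma}
\begin{proof}
Every point of the end can be reached from the singular point by a progressive path along which $f$ is recessive at the singular point. For $f_+$ and $g_\pm$, use a path on which $\int\sqrt\phi$ has constant imaginary part. For $f_-$, we have $\sqrt\phi\approx-i\kappa(r_+)(2d)^{-1}d\log(r-r_+)$ with $\Re\kappa(r_+)\ne0$, so a tight logarithmic spiral in the appropriate sense will do.

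On these paths $\int(|\eta|^2|d\zeta|+|d\eta|)=O(h)$. The Liouville--Green theorem \cite[Ch.~6, \S11]{Olv} then says that $f$ is a constant multiple of $P^{-1/4}e^{\zeta}(1+O(h))$, with the corresponding formula for $f'$. The constant is read off from the normalization of $f$. For $f_-$ it contains $h^{2\sigma}/\Gamma(1-2\sigma)$, and $h$ times the logarithm of the modulus of this factor converges by Stirling's formula.
\end{proof}

\begin{lemma}\label{lem:upper}
For every $\mu\in\bbR$, the $u_h$ are locally uniformly bounded above on $\calZ\times\bbC$, and the $v_h$ on $\bbC^2$. Also $v_h(0,-1)\ge0$ for small $h$.
\end{lemma}
The proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:range}
\begin{enumerate}
\item If $D=0$, then for some integer $\ell\ge\max(|m|,|s|)$,
\[
|\Lambda-\ell(\ell+1)+s^2|\le a^2|\omega|^2+2a|\omega|(|m|+|s|).
\]
Also $\Lambda=t+a^2\omega^2t'+2as\omega t''-2am\omega$ for some $t\ge0$, $t'\in[0,1]$ and $t''\in[-1,1]$.
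\item There is $\epsilon_0>0$ such that, if $|\Re\omega|+|m|+1\le\epsilon_0\Im\omega$, then
\[
D=0\ \Rightarrow\ \Re\Lambda\ge-(a^2+\tfrac13r_+^2)|\omega|^2,\qquad
W=0\ \Rightarrow\ \Re\Lambda\le-(a^2+\tfrac23r_+^2)|\omega|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $L=-\partial_xq\partial_x+(m+sx)^2/q$ is self-adjoint and nonnegative, with eigenvalues $\ell(\ell+1)-s^2$ for $\ell\ge\max(|m|,|s|)$. If $D=0$, then $\Lambda$ is an eigenvalue of the bounded perturbation $L+a^2\omega^2q+2as\omega x-2am\omega$. This gives (1) and the first half of (2).

For the second half, $f_+$ is now a nonzero multiple of $f_-$ and decays at both ends of $(r_+,\infty)$. Integration by parts gives $\int\Re(P_\rad/\Delta)|f_+|^2dr\le0$. But
\[
\frac{P_\rad}\Delta=\Lambda+|\omega|^2\frac{(r^2+a^2)^2}{\Delta}(1+O(\epsilon_0)),\qquad\frac{(r^2+a^2)^2}\Delta\ge r_+^2+a^2 .\qedhere
\]
\end{proof}

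\section{Analysis at the low-frequency corner}\label{sec:corner}

\begin{proposition}\label{prop:corner}
There are $\epsilon,\Lambda_0>0$ such that $W\ne0$ whenever
\[
\omega\in\calZ,\qquad|\Lambda|\ge\Lambda_0,\qquad|\arg\Lambda|\le\epsilon,\qquad m^2\le2|\Lambda|,\qquad|\omega|^2\le\epsilon^2|\Lambda| .
\]
\end{proposition}
\begin{proof}
Take $h=|\Lambda|^{-1/2}$, so that $|z|\le\epsilon$ and $|hm|\le\sqrt2$. We will choose $t_0$ large, and then $\epsilon$ and $h$ small.

\emph{The front edge and the corner.} On the ray $r=te^{i\vartheta}$ we have $zr=i\varrho$, where $\varrho=|z|t$. Hence, for $t\ge t_0$,
\[
h^2P_\rad=r^2(1+\varrho^2)\big(1+O(\epsilon+h+1/t)\big),\qquad|P_\rad'|\le C|P_\rad|/t .
\]
Choose the branch $\sqrt{P_\rad}\approx-h^{-1}r\sqrt{1+\varrho^2}$. Then the ray, traversed inwards, is progressive, and $\eta=O(h)$ on it. Both statements are uniform in $\varrho\in(0,\infty)$. For $f_+$ we have $n\to1$ as $t\to\infty$. By Lemma \ref{lem:ric}, $n=1+O(h)$ at $t=t_0$.

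\emph{The stationary edge.} Continue from $t_0e^{i\vartheta}$ along two paths, labeled $\pm$. The path $\pm$ first follows the logarithmic spiral to $M\pm it_0/2$ on which $\arg r$ moves from $\vartheta$ to approximately $\pm\pi/2$. It then follows the vertical segment to $r=M$.

On the spirals $d\zeta\approx-h^{-1}dr/r$, so they are progressive, with an absolute constant $c$. On the segments $r=M\pm it$ we have $\Delta=-(t^2+d^2)$ and
\[
h^2P_\rad=-(t^2+d^2+a^2h^2m^2)+O_{t_0}(\epsilon+h),
\]
so they are progressive too. By Lemma \ref{lem:ric}, the values of $\Delta f_+'/f_+$ reached at $r=M$ along the two paths are close, in relative terms, to
\[
\mp\, ih^{-1}(d^2+a^2h^2m^2)^{1/2}.
\]
In particular they differ. But the two paths differ by a loop around $r_+$. If $W$ vanished, then $f_+'/f_+$ would be single-valued around $r_+$, by Remark \ref{rem:horizon}.
\end{proof}

The same two scales handle bounded $\Lambda$. For $s=0$, non-accumulation at zero is due to Stucker \cite{St24}.

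\begin{proposition}\label{prop:zero}
For fixed $m$, there is no sequence of common zeros $(\omega_k,\Lambda_k)\in\calZ\times\bbC$ of $W$ and $D$ with $\omega_k\to0$ and $\Lambda_k$ bounded.
\end{proposition}
\begin{proof}
Suppose there is one. After passing to a subsequence, $\vartheta_k$ converges, and by Lemma \ref{lem:range}, $\Lambda_k\to\ell(\ell+1)-s^2$ for some integer $\ell\ge|s|$. On the ray $r=e^{\tau+i\vartheta_k}$, put $Y=(\Delta/r)^{1/2}f_+$ and $\varrho=|\omega_kr|$. Then
\[
\partial_\tau^2Y=\Big(\frac14+\frac{r^2(P_\rad-d^2)}{\Delta^2}\Big)Y
=\Big((\ell+\tfrac12)^2+2s\varrho+\varrho^2+o(1)+O\Big(\frac{1+\varrho^2}{|r|}\Big)\Big)Y .
\]
Since $\ell+\frac12>|s|$, the coefficient has positive real part for $\tau\ge\tau_0$ and large $k$, with $\tau_0$ independent of $k$. So $|Y|^2$ is convex there. It tends to zero, so it is nonincreasing.

Normalize the Cauchy data of $f_+$ at $\tau_0$, and pass to a limit. We obtain a nonzero solution $f$ of \eqref{eq:rad} with $\omega=0$, such that $(r-r_+)^\sigma f$ is holomorphic at $r_+$ and $f=O(|r|^{-1/2})$ along a ray. This equation has regular singularities, with behavior $r^\ell$ or $r^{-\ell-1}$ at infinity and exponents $\pm(\sigma-s)$ at $r_-$. Thus
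\[
F=(r-r_+)^\sigma(r-r_-)^{s-\sigma}f
\]
is holomorphic at $r_+$, and holomorphic at infinity with a zero of order $\ell+1-s$. Hence it is single-valued around $r_-$, where its exponents have real parts $0$ and $s$. So $F$ is rational, and its only possible pole has order at most $\max(-s,0)<\ell+1-s$. This forces $F=0$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:loc}
Common zeros of $W$ and $D$ with $\omega\in\calZ$ satisfy $m^2+|\Lambda|\le C(1+|\omega|^2)$. They are isolated, and $N(R)<\infty$ for all $R$.
\end{corollary}
\begin{proof}
If the integer $\ell$ in Lemma \ref{lem:range}(1) exceeds a large multiple of $1+|\omega|$, then Proposition \ref{prop:corner} applies. This gives the bound. A common irreducible component of $\{W=0\}$ and $\{D=0\}$ would therefore project properly to $\calZ$, hence onto $\calZ$. That contradicts Lemma \ref{lem:range}(2). Finiteness now follows from Proposition \ref{prop:zero}.
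\end{proof}

\section{Periods and their properties}\label{sec:periods}

Fix $\mu$. A \emph{period} is the integral of $\sqrt\phi$ over a cycle, avoiding the poles, on the elliptic curve $w^2=P^0$. It is a locally defined holomorphic function of $(z,E)$. We call it \emph{essential} if the cycle is nonzero in the homology of the compact curve.

If $\Pi$ is essential, then $\partial_E\Pi$ is a period of the holomorphic differential over a nontrivial cycle, so $\partial_E\Pi\ne0$. An inessential period is a sum of residues. In the radial case these are multiples of $\kappa(r_\pm)$ and $Mz$, so they are affine functions of $z$ alone. In the angular case they are constants.

Let $z$ range over a small disc on which $z\kappa(r_+)\kappa(r_-)\ne0$, and let $E\to\infty$. Two roots of $P^0_\rad$ tend to $r_\pm$, and the other two are asymptotic to $\pm\sqrt E/z$. A large fixed circle separates the two pairs. It lifts to a nontrivial cycle $\delta_0$, whose period is $2\pi i$ times
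\[
A_M=\frac1{2\pi i}\oint\frac{\sqrt{E\Delta-\kappa^2}}{\Delta}\,dr=\sqrt E-\frac{a_1}{2E^{1/2}}-\frac{a_2}{8E^{3/2}}-\cdots .
\]
Here $a_k$ is the coefficient of $r^{-1}$ in the expansion of $\kappa^{2k}\Delta^{-k-1/2}$ at infinity. The corresponding angular period is $2\pi iA_0$. We have
\[
(1-2Mt+a^2t^2)^{-\beta}=1+2\beta Mt+\big(2\beta(\beta+1)M^2-\beta a^2\big)t^2+\cdots .
\]
Using this with $\beta=3/2$ and $\beta=5/2$ gives
\begin{equation}\label{eq:A}
A_M-A_0=-\frac{15M^2z^2}{4E^{1/2}}+\frac{70M^2a\mu z^3+c\,z^4}{8E^{3/2}}+O(E^{-5/2}),
\end{equation}
where $c$ depends only on $M$ and $a$. Let $\calM$ denote analytic continuation as $\sqrt E$ goes once around a large circle.

\begin{lemma}\label{lem:mono}
If $\Pi$ is an essential radial period in this region, then $\calM^j\Pi$ is a polynomial in $j$ of degree at most one. Its leading coefficient is $\Pi^\flat=kA_M+l(z)$, with $k\ne0$ and $l$ affine. For an essential angular period the same holds with $A_0$ in place of $A_M$, and with $l$ constant.
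\end{lemma}
\begin{proof}
The outer pair of roots makes a full turn around the inner pair. So $\calM$ acts on the homology of the compact curve by $\delta\mapsto\delta\pm2(\delta\cdot\delta_0)\delta_0$. It fixes $A_M$ and the residues. Let $\delta$ be the class defining $\Pi$. If $\delta\cdot\delta_0=0$, then $\delta$ is a nonzero multiple of $\delta_0$, and $\Pi$ itself has the stated form. Otherwise $\calM\Pi-\Pi$ does.
\end{proof}

The next statement uses the shifted variable $B=E-a^2z^2+2a\mu z$.

\begin{proposition}\label{prop:periods}
Let $\mu\ne0$, let $\Pi$ be an essential radial period, and let $\Theta$ be an essential angular period.
\begin{enumerate}
\item $d\Pi\wedge d\Theta$ does not vanish identically.
\item Suppose $\Pi$ is defined near a point with $z\in i\bbR$ and $B\in\bbR$. Put $\Pi^*(z,B)=-\overline{\Pi(-\bar z,\bar B)}$. Then $\Pi-\Pi^*$ does not vanish identically.
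\end{enumerate}
\end{proposition}
\begin{proof}
Periods continue analytically along any path in $\bbC^2$ which avoids a certain algebraic curve. So an identity between periods can be carried to the region of Lemma \ref{lem:mono}.

(1) If $d\Pi\wedge d\Theta=0$, then applying $\calM^j$ and taking the top coefficient in $j$ gives $d\Pi^\flat\wedge d\Theta^\flat=0$. Thus $d(A_M+\alpha z)\wedge dA_0=0$ for some $\alpha\in\bbC$. By \eqref{eq:A}, this form equals
\[
\Big(\frac\alpha{2E^{1/2}}-\frac{15M^2z}{4E}+O(E^{-3/2})\Big)dz\wedge dE ,
\]
which is not identically zero.

(2) Complex conjugation shows that $\Pi^*$ is an essential radial period for the parameter $-\mu$. Regard $A_M$ as a function of $(z,B,\mu)$. If $\Pi=\Pi^*$, then Lemma \ref{lem:mono} shows that $kA_M(z,B,\mu)-k'A_M(z,B,-\mu)$ is independent of $B$, for some nonzero $k,k'$. The terms of order $\sqrt B$ give $k=k'$.

Now $P^0_\ang=a^2z^2q^2+\mu^2-(B+a^2z^2)q$, so $A_0$ is even in $\mu$. Substituting $E=B+a^2z^2-2a\mu z$ in \eqref{eq:A}, the part of $A_M$ which is odd in $\mu$ is
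\[
\Big(\frac{35}4-\frac{15}4\Big)M^2a\mu z^3B^{-3/2}+O(B^{-5/2}).
\]
This depends on $B$, a contradiction.
\end{proof}

\section{Analysis away from the corner}\label{sec:geo}

Remove the two double poles from the plane, and give the result the metric $|\phi|^{1/2}$. This metric is complete. It is flat except at the zeros of $\phi$, and a zero of order $k$ is a cone point of angle $(k+2)\pi$. The universal cover is therefore a CAT(0) space \cite[Ch.~II.4--5]{BH}.

Any two points of the cover are joined by a unique geodesic. It consists of straight segments which meet at zeros of $\phi$, making an angle of at least $\pi$ on each side. By uniqueness and the Arzel\`a--Ascoli theorem, it depends continuously on $(z,E)$.

A straight segment from a zero to a zero, with none in between, is a \emph{saddle connection}. Its two lifts to the elliptic curve form a cycle, and so define a period. A segment is \emph{vertical} if $\Re\sqrt\phi=0$ along it.

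\begin{lemma}\label{lem:saddle}
Suppose the zeros of $\phi$ are simple. Then a vertical saddle connection either has an essential period, or is a loop around a single double pole at which $\sqrt\phi$ has real residue.
\end{lemma}
\begin{proof}
A vertical saddle connection does not cross itself. If it joins distinct zeros, its preimage is a nonseparating curve on the torus. Otherwise it is a loop, and it separates the other three zeros as $1+2$ or $0+3$. In the first case it can be pushed off its base point to a curve with two zeros on each side, whose lifts are nonseparating.

In the second case the loop bounds a disc in the Riemann sphere containing no zero, with one corner of interior angle $\pi$ or $2\pi$. By Gauss--Bonnet (Teichm\"uller's lemma \cite[\S14]{Str}), the orders of the poles in this disc add up to $2$ or $3$ respectively. The available orders are $2,2,4$, so the disc contains exactly one double pole. Its residue is real because the loop is vertical.
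\end{proof}

\begin{proposition}\label{prop:limit}
For every $\mu\in\bbR$, the $u_h$ converge in $L^1_{\mathrm{loc}}(\calZ\times\bbC)$ to a psh function $u_\mu$, independent of $s$ and locally bounded off $\calL$.

Every point outside $\calL\cup\calD$ has a neighborhood, with finitely many essential radial periods $\Pi_i$ on it, having the following property. On any compact subset disjoint from the walls $\{\Re\Pi_i=0\}$, we have $W\ne0$ for small $h$, and $u_h\to u_\mu$ uniformly.

If $\mu\ne0$, the same statements hold for $v_h$ and $D$, with essential angular periods $\Theta_j$.
\end{proposition}

\begin{proof}
We begin with the radial equation. Fix a parameter $p_0=(z_0,E_0)\notin\calL$, possibly in $\calD$. Lift the ends of $f_\pm$ to the universal cover as prescribed by the definition of $W$.

\emph{Step 1: the endpoints.} Let $b_\pm$ be points in the two ends. Call the geodesic from $b_-$ to $b_+$ \emph{admissible} if $\lim h\log|f_-|$ has positive derivative along it at $b_-$, and $\lim h\log|f_+|$ has negative derivative along it at $b_+$. Admissibility is an open condition on the parameter.

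We choose $b_\pm$ as follows. The end of $f_+$ contains a Euclidean half-plane with vertical boundary, into which $f_+$ decays. Let $b_+$ be an interior point of it. Any geodesic reaching $b_+$ from outside the half-plane has the required final direction.

The end of $f_-$ contains a straight ray $\gamma_-(t)$, spiraling into $r_+$, along which $f_-$ decays. Let $b_-=\gamma_-(t)$. By CAT(0) comparison, the angle at $\gamma_-(t)$ between the geodesics to $\gamma_-(0)$ and to $b_+$ tends to zero as $t\to\infty$. So for large $t$, the geodesic $\gamma_p$ from $b_-$ to $b_+$ is admissible for all $p$ near $p_0$.

\emph{Step 2: the limit.} Suppose that $p\notin\calD$ and that $\gamma_p$ contains no vertical saddle connection. By admissibility, its first and last segments are not vertical either.

At a simple zero, the three vertical directions bound three sectors of angle $\pi$. The geodesic enters and leaves the zero through two different sectors. These are adjacent, and together they form a plane slit along a vertical half-line. We can therefore replace the corner by a small detour across their common side, on which $\Re\int\sqrt\phi$ is strictly monotone. The zero is a regular point of the ODE, so the detour does not affect analytic continuation.

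After doing this at each zero, we have a path from $b_-$ to $b_+$ along which $\Re\sqrt\phi>0$. The same path works for nearby parameters. By Lemmas \ref{lem:ric} and \ref{lem:ends}, at $b_+$ we have $n\to1$ for $f_-$ and $n\to-1$ for $f_+$. Hence $W\ne0$ for small $h$, and $u_h$ converges uniformly near $p$. The limit at $p$ is
\begin{equation}\label{eq:length}
u_\mu(p)=\lim_{h\to0}h\log|f_-(b_-)f_+(b_+)|+\int_{\gamma_p}\big|\Re\sqrt\phi\,\big| .
\end{equation}

\emph{Step 3: the walls.} Let $p_1\notin\calD$ be near $p_0$. As $p\to p_1$, we have $\gamma_p\to\gamma_{p_1}$. So each saddle connection in $\gamma_p$ shadows a chain of consecutive saddle connections in $\gamma_{p_1}$, passing the intermediate zeros on one side or the other. Its period is a signed sum of the continuations of their periods. Only finitely many holomorphic functions arise in this way.

Keep those which occur as periods of vertical saddle connections. The residues at $r_\pm$ are not real off $\calL$, so by Lemma \ref{lem:saddle} the periods we have kept are essential. These are the $\Pi_i$. Step 2 applies off the walls, which have measure zero because $\partial_E\Pi_i\ne0$.

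Thus $u_h$ converges almost everywhere. By Lemma \ref{lem:upper} and the compactness theorem for subharmonic functions \cite[Thm.~4.1.9]{Hor}, it converges in $L^1_{\mathrm{loc}}$ to a psh function. The integral in \eqref{eq:length} is nonnegative. So $u_\mu$ is bounded below almost everywhere near $p_0$, hence everywhere near $p_0$.

\emph{Step 4: the angular equation.} Now the residues are real, so $\pm1$ are surrounded by small closed vertical curves $C_\pm$. At the parameter $p_0$, take a shortest path from $C_-$ to $C_+$, and let $b_\pm$ be its endpoints. This path is an embedded geodesic, perpendicular to $C_\pm$, so it is admissible for $g_\pm$.

The path extends to a simple arc from $-1$ to $1$. Every such arc in $\bbC$ is isotopic to $[-1,1]$ with endpoints fixed. Winding around $\pm1$ changes $g_\pm$ only by a sign, so the Wronskian computed along the path is $\pm D$.

For $p$ near $p_0$, the geodesic $\gamma_p$ is close to an embedded arc, so it contains no loop around a pole. Steps 2 and 3 therefore apply, and \eqref{eq:length} gives $v_\mu$ with $g_\pm$ in place of $f_\pm$.
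\end{proof}

\section{Intersection of the spectral curves}\label{sec:int}

Let $T_h=dd^cv_h$ and $\nu_h=dd^c(u_hT_h)$. By the Poincar\'e--Lelong formula and Corollary \ref{cor:loc}, $\nu_h$ is $h^2$ times the counting measure of the common zeros of $W$ and $D$, with multiplicity. Let $\pi(z,E)=z$. By Corollary \ref{cor:loc}, $\pi$ is proper on the supports of the $\nu_h$, uniformly in $h$.

\subsection{A test function}\label{subsec:test}

Let $\mathbb D$ be a closed disc in $\{|\Re z|+|\mu|+1<\epsilon_0\Im z\}$. Let $\calO\Subset\calZ$ be a simply connected domain with analytic boundary which contains $\mathbb D$. For large $C_1$, define the \emph{good set}
\[
\calG=(\mathbb D\times\bbC)\cup\big(\overline\calO\times\{|E|\ge C_1\}\big).
\]
By Lemma \ref{lem:range} and Proposition \ref{prop:corner}, for small $h$ the part of $\supp T_h$ near $\calG$ lies in a fixed closed set, on a fixed neighborhood of which $W$ has no zeros. On that neighborhood the $u_h$ are pluriharmonic. They converge there in $L^1_{\mathrm{loc}}$, hence locally uniformly.

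Let $G>0$ be the Green function of $\calO$ with pole at the center of $\mathbb D$. It has no critical points. Let $w(z)$ equal $G^4$ on $\calO\setminus\mathbb D$, vanish outside $\calO$, and be smooth and positive on $\mathbb D$. Let $\chi\in C_c^\infty(\bbC;[0,1])$ equal $1$ on $\{|E|\le C_1\}$. Put
\[
\varphi=\chi(E)\,w(z)\,e^{\varepsilon|E|^2},\qquad\varepsilon=C_1^{-2}.
\]
Then $\varphi\in C_c^3$ is nonnegative. It is strictly psh on $(\calO\times\bbC)\setminus\calG$. Indeed, there $w_{z\bar z}=12G^2|G_z|^2>0$, and the determinant of the Levi form is
\[
\varepsilon e^{2\varepsilon|E|^2}G^6|G_z|^2\big(12-4\varepsilon|E|^2\big)>0 .
\]

\begin{lemma}\label{lem:mass}
For every $\mu\in\bbR$, the masses of $\nu_h$ and of $u_hT_h$ are locally bounded on $\calZ\times\bbC$ as $h\to0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:upper}, the $v_h$ are bounded in $L^1_{\mathrm{loc}}$, so the masses of the $T_h$ are locally bounded. Choose $C_0$ with $u_h\le C_0$ on $\supp\varphi$. Since $T_h$ is closed,
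\[
\int\varphi\,d\nu_h+\int_{(\calO\times\bbC)\setminus\calG}(C_0-u_h)\,T_h\wedge dd^c\varphi=\int_{\calG}(u_h-C_0)\,T_h\wedge dd^c\varphi .
\]
The right-hand side is bounded, and both terms on the left are nonnegative. Every point of $\calZ$ lies in some $\calO$, so the lemma follows.
\end{proof}

\subsection{The defect current}

\begin{lemma}\label{lem:tangent}
Let $S$ be a positive $(1,1)$-current on an open subset of $\bbC^2$, such that $dd^cS$ is a signed measure. For any smooth real function $\rho$, the measure $S\wedge i\partial\rho\wedge\bar\partial\rho$ gives no mass to $\{\rho=0\}$.
\end{lemma}
\begin{proof}
Let $\chi$ be a cutoff, and let $\beta\in C_c^\infty(\bbR)$ satisfy $\beta''(0)=1$. The pairing of $dd^cS$ with $\chi\,t^2\beta(\rho/t)$ is $O(t^2)$. It also equals
\[
\frac1\pi\int\chi\,\beta''(\rho/t)\,S\wedge i\partial\rho\wedge\bar\partial\rho+O(t).
\]
Let $t\to0$ and use dominated convergence.
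\end{proof}

For $\mu\ne0$, let $T=dd^cv_\mu$ and $\calZ_\mu=\calZ\cap\{\Re z>-|\mu|\Omega_+\}$. The latter is a neighborhood of $\{\Re z\ge0\}\setminus\{0\}$.

\begin{proposition}\label{prop:intersect}
Let $\mu\ne0$. Then $u_\mu T$ has locally finite mass, so $\nu_\mu=dd^c(u_\mu T)$ is a positive measure. Moreover, $\pi_*\nu_h\to\pi_*\nu_\mu$ vaguely on $\calZ_\mu$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:mass}, it suffices to consider a sequence along which $u_hT_h$ converges to a current $X$. Then $\nu_h\to\nu_\infty:=dd^cX\ge0$.

If $\tilde u\ge u_\mu$ is continuous, then Hartogs' lemma \cite[Thm.~4.1.9]{Hor} gives $X\le\tilde uT$. Letting $\tilde u$ decrease to $u_\mu$, we find that $u_\mu T$ has locally finite mass and that
\[
S:=u_\mu T-X\ge0,\qquad dd^cS=\nu_\mu-\nu_\infty .
\]
By \S\ref{subsec:test}, $S$ vanishes near every good set. In particular, $\pi$ is proper on $\supp S$.

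\emph{Off $\calL$, the support of $S$ is pluripolar.} Work near a point outside $\calL\cup\calD$, with the periods $\Pi_i,\Theta_j$ of Proposition \ref{prop:limit}. Off the radial walls, $u_h$ converges locally uniformly, so $S=0$. Off the angular walls, $T_h$ is eventually zero on compact sets, so again $S=0$. Hence $S$ is carried by the finitely many sets
\[
\Sigma_{ij}=\{\Re\Pi_i=\Re\Theta_j=0\}.
\]
By Lemma \ref{lem:tangent}, the measure
\[
S\wedge\big(i\,d\Pi_i\wedge d\bar\Pi_i+i\,d\Theta_j\wedge d\bar\Theta_j\big)
\]
vanishes on $\Sigma_{ij}$. The form in parentheses is positive definite wherever $d\Pi_i\wedge d\Theta_j\ne0$. So, locally, $\supp S$ lies in the finite union of the sets $\{d\Pi_i\wedge d\Theta_j=0\}$. By Proposition \ref{prop:periods}(1), these are proper analytic subsets. Including $\calD$, we see that $\supp S\setminus\calL$ lies in a countable union of complex curves.

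\emph{Off $\calL$, the current $S$ vanishes over $\calZ_\mu$.} The functions $u_\mu,v_\mu$ are locally bounded off $\calL$. The measure $dd^cu\wedge dd^cv$ of two locally bounded psh functions does not charge pluripolar sets \cite{BT}. So, off $\calL$, the measure $\nu_\mu$ gives no mass to $\supp S$. Since $dd^cS$ is supported in $\supp S$, it follows that $dd^cS\le0$ off $\calL$.

Remove the lines $\Re z=\mu\Omega_\pm$ from $\calZ_\mu$. Each remaining component contains points with bounded real part and arbitrarily large imaginary part. So each point of a component lies in a domain $\calO$ as in \S\ref{subsec:test}, whose closure is contained in that component. For the corresponding test function,
\[
\int S\wedge dd^c\varphi=\int\varphi\,dd^cS\le0 .
\]
But $S=0$ near $\calG$, and $dd^c\varphi$ is positive definite elsewhere over $\calO$. Hence $S=0$ over $\calO$.

\emph{Conclusion.} Over $\calZ_\mu$, the current $S$ is carried by $\calL$. Lemma \ref{lem:tangent} with $\rho=\Re z-\mu\Omega_\pm$ gives $S\wedge dz\wedge d\bar z=0$ there. Thus, for $\psi\in C_c^\infty(\calZ_\mu)$,
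\[
\int\psi(z)\,d(\nu_\mu-\nu_\infty)=\int S\wedge dd^c\psi(z)=0 .\qedhere
\]
\end{proof}

\section{Analysis at the cut and at the trapped set}\label{sec:limit}

\begin{proposition}\label{prop:cut}
If $\mu\ne0$, then $\nu_\mu(\{\Re z=0\})=0$.
\end{proposition}
\begin{proof}
The set $\{\Re z=0\}$ is disjoint from $\calL$, so $\nu_\mu$ does not charge pluripolar subsets of it. In particular we may ignore $\calD$.

By Lemma \ref{lem:range}(1), we have $|\Im B|\le a^2|\Im z^2|$ on $\supp T$. Off the radial walls, $u_\mu$ is pluriharmonic and $\nu_\mu=0$. So, locally, the restriction of $\nu_\mu$ to $\{\Re z=0\}$ is carried by the sets
\[
\{z\in i\bbR,\ B\in\bbR,\ \Re\Pi_i=0\}.
\]
Such a set lies in $\{\Pi_i=\Pi_i^*\}$, which is a proper analytic subset by Proposition \ref{prop:periods}(2).
\end{proof}

\begin{proposition}\label{prop:positive}
If $-3a<\mu<0$, then $1\in\supp\pi_*\nu_\mu$.
\end{proposition}
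\begin{proof}
For real $z$ near $1$, put $b=az-\mu$, so that $0<b<4az$ and $\kappa=zr^2+ab$. The top of the radial potential barrier is at
\[
E_*(z)=\min_{r>r_+}\kappa^2/\Delta .
\]
For $E>0$, the function $\kappa-\sqrt{E\Delta}$ is strictly convex on $(r_+,\infty)$. So $E_*$ is smooth, and $P^0_\rad$ has no roots in $(r_+,\infty)$ if $E<E_*$, and two simple roots if $E>E_*$. Since $\kappa^2\ge4zabr^2$ and $\Delta<r^2$, we have $E_*>b^2$. Evaluating at the minimum point,
\[
E_*'(z)=2\kappa(r^2+a^2)/\Delta>2\kappa>2ab .
\]
We show that $p_0=(1,E_*(1))$ lies in $\supp\nu_\mu$.

\emph{The angular current near $p_0$.} Since $E_*>b^2$, the quartic $P^0_\ang$ at $p_0$ has exactly two roots $\pm x_0$ in $(-1,1)$, and all its roots are simple. The real interval is an admissible geodesic, with angles $3\pi/2$ at $\pm x_0$ and one saddle connection. This shape persists for nearby parameters. By \eqref{eq:length}, $v_\mu$ is a pluriharmonic function plus $|\Im I|$, where
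\[
I=\int_{-x_0}^{x_0}\sqrt{Eq-(azq-\mu)^2}\,\frac{dx}q .
\]
Hence, near $p_0$, the current $T$ is a positive multiple of $\int[I=t]\,dt$, with $t$ real. Each leaf $\{I=t\}$ is a graph $E=E_t(z)$, which is real for real $z$. Its slope $-I_z/I_E$ is an average of $2a(azq-\mu)$, so it is at most $2ab$. The real part of each leaf near $p_0$ therefore crosses the curve $E=E_*(z)$ transversally.

\emph{The radial potential near $p_0$.} We claim that, for real $(z,E)$ near $p_0$ with $E\ne E_*(z)$,
\begin{equation}\label{eq:real}
u_\mu=u_0(z)+\int_{r_+}^\infty\frac{\max(P^0_\rad,0)^{1/2}}\Delta\,dr,\qquad u_0=\lim_{h\to0}h\log\Big|\frac{h^{2\sigma}}{\Gamma(1-2\sigma)}\Big| .
\end{equation}
On the real axis, $h\log|f_-|\to u_0$ near $r_+$, and $h\log|f_+|\to0$ near infinity. A long interval in $(r_+,\infty)$ is a geodesic. It is vertical except on the barrier, if there is one. Move its left endpoint slightly down and its right endpoint slightly up. The resulting geodesic is admissible and has no vertical segment, and Step 2 in the proof of Proposition \ref{prop:limit} gives \eqref{eq:real}. By Stirling's formula, $u_0$ is real analytic.

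If $\nu_\mu$ vanished near $p_0$, then $u_\mu$ would be harmonic on almost every leaf, hence real analytic along its real part. But by \eqref{eq:real}, $u_\mu-u_0$ vanishes on one side of the crossing and is positive on the other.
\end{proof}

\section{Main proof}\label{sec:main}

We now prove Theorem \ref{thm2}. The assertions about $u_\mu$, $v_\mu$ and $\nu_\mu$ are Propositions \ref{prop:limit}, \ref{prop:intersect} and \ref{prop:cut}. It remains to sum over $m$.

Take $h=1/R$, and write $\nu_{h,m}$ to indicate the dependence on $m$. Let $\psi\in C_c(\calZ\times\bbR)$. Then
\begin{equation}\label{eq:sum}
h^3\sum_{\Re\omega>0}\psi(h\omega,hm)=\int_\bbR\int_{\{\Re z>0\}}\psi\big(z,h\lfloor\mu/h\rfloor\big)\,d\nu_{h,\lfloor\mu/h\rfloor}\,d\mu .
\end{equation}
For each $\mu\ne0$, the inner integral converges to $\int_{\{\Re z>0\}}\psi(z,\mu)\,d\nu_\mu$, by Propositions \ref{prop:intersect} and \ref{prop:cut}. It is bounded uniformly in $\mu$ and small $h$. Otherwise there would be a sequence with $hm$ convergent which contradicts Lemma \ref{lem:mass}. So, by dominated convergence, the limit of \eqref{eq:sum} is $\int\psi\,d\mathsf N$, where
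\[
\mathsf N=1_{\{\Re z>0\}}\,\pi_*\nu_\mu\,d\mu .
\]

Replacing $h$ by a multiple of $h$ shows that $\mathsf N$ is homogeneous of degree three in $(z,\mu)$. In particular it does not charge the sets $\{|z|=\text{const}\}$. By Corollary \ref{cor:loc}, the modes with $|\omega|\le R$ have $|m|\le CR$ for $R\ge1$. Hence \eqref{eq:main} holds if both sides are restricted to an annulus $\delta\le|z|\le1$.

It follows that $N(R)-N(R/2)\le CR^3$ for large $R$. Since $N$ is finite, summing dyadically gives $N(R)\le CR^3$ for $R\ge1$. The disc $|z|<\delta$ therefore contributes $O(\delta^3)$ to each side of \eqref{eq:main}. Letting $\delta\to0$ proves \eqref{eq:main}, and shows that its right-hand side is a finite measure.

Finally, Proposition \ref{prop:positive} and homogeneity show that this measure gives positive mass to every sector $\{|\arg z|<\theta\}$. This completes the proof of Theorem \ref{thm2}, and with it the proof of Theorem \ref{thm1}. \qed

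\appendix

\section{Bounds on the Wronskians}\label{app}

We prove Lemma \ref{lem:upper}. Let $(z,E)$ range over a compact set. The coefficients of $f_-$ obey a recurrence
\[
n(n-2\sigma)c_n=\sum_{j=1}^4O\big((n+1/h)^2\big)c_{n-j},\qquad c_0=\frac{h^{2\sigma}}{\Gamma(1-2\sigma)} .
\]
Since $|\sigma|=O(1/h)$, induction gives
\[
|c_n|\le|c_0|\prod_{k=1}^n\frac{C(k+1/h)^2}{k\,|k-2\sigma|}
=\Big|\frac{h^{2\sigma}}{\Gamma(n+1-2\sigma)}\Big|\prod_{k=1}^n\frac{C(k+1/h)^2}{k},
\]
where $C$ is large enough that each factor in the first product is at least one. The last bound persists, by continuity, when $2\sigma$ is a positive integer.

Stirling's formula gives $|1/\Gamma(\xi)|\le h^{\Re\xi}e^{O(1/h)}$ for $|\xi|=O(1/h)$. Also $\prod_{k\le n}(k+1/h)/k\le2^{n+1+1/h}$. So $|c_n|\le e^{O(1/h)}$ for $n=O(1/h)$. Once $k$ exceeds a large multiple of $1/h$, the factors in the first product are bounded. Hence $|c_n|\le e^{C/h}C^n$ for all $n$.

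Thus $f_-$ and $f_-'$ are $e^{O(1/h)}$ at a fixed point near $r_+$. By Lemma \ref{lem:ends}, the same holds for $f_+$ at a fixed point in its end. Continuing along a compact path costs a factor $e^{O(1/h)}$, by Gr\"onwall's inequality. This bounds $u_h$ from above. The argument for $v_h$ is the same, with $n(n+|m\pm s|)$ in place of $n(n-2\sigma)$ and no Gamma function.

For the lower bound, take $\omega=0$ and $\Lambda=-h^{-2}$. Put $\ell_0=\max(|m|,|s|)$ and $\tau^2=h^{-2}-s^2-\frac14$. Then
\[
F_\pm={}_2F_1\Big(\ell_0+\tfrac12+i\tau,\ \ell_0+\tfrac12-i\tau;\ 1+|m\pm s|;\ \tfrac12(1\mp x)\Big),
\]
and these series have positive coefficients. Evaluating at $x=0$, for small $h$,
\[
D=F_+F_-'-F_+'F_-\ge F_-'(0)\ge\frac{\tau^2}{2(1+|m-s|)}\ge1 . \qed
\]

\end{document}
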